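# Finite jet determination on smooth CR manifolds of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that CR diffeomorphisms of a smooth CR manifold are determined by a finite jet at every point where the manifold is of finite type and formally holomorphically nondegenerate. This covers all smooth hypersurfaces of finite D'Angelo type. The codimension is arbitrary, embeddability is not needed, and finite smoothness suffices. We also prove finite jet determination, with locally bounded order, at every point of a connected, holomorphically nondegenerate real-analytic generic submanifold that is of finite type somewhere.

## 1. Introduction

### Previous results

Baouendi, Mir and Rothschild [BMR] proved finite jet determination for equivalences of real-analytic generic submanifolds that are of finite type and holomorphically nondegenerate. For $C^\infty$ manifolds their formal argument shows that a finite jet determines the *Taylor series* of the map. The same is true of the theorem of Lamel and Mir [LM1]. Determining the map itself is a unique continuation problem. To my knowledge it had been solved in two situations; see [LM3] for a survey.

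* **Finitely nondegenerate points.** After Cartan, Tanaka and Chern–Moser [CM], this is due to Ebenfelt [E] for hypersurfaces and to Kim and Zaitsev [KZ] in any codimension. Ebenfelt and Lamel [EL] treated embeddings. For recent work on the jet order in the Levi-nondegenerate case, see [BM].
* **Perturbations of "admissible" polynomial model hypersurfaces.** This is due to Bertrand and Della Sala [BD] and to Bertrand, Della Sala and Lamel [BDL], using generalized stationary discs. These models are generically Levi-nondegenerate, and even in $\mathbb C^2$ not every finite type model is admissible. In higher codimension, discs were constructed in [ABMOZ], where jet determination is left open.

At points of infinite type of real-analytic manifolds, finite jet determination is known for holomorphically nondegenerate hypersurfaces. This conjecture, which goes back to Baouendi, Ebenfelt and Rothschild, was proved by Juhlin [J] after partial results in [ELZ, LM2].

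### Definitions

A CR manifold is a manifold $M$ with an involutive subbundle $\mathcal V\subset\mathbb CTM$ such that $\mathcal V\cap\bar{\mathcal V}=0$. It is of class $C^\ell$ if $\mathcal V$ has local frames $L_1,\dots,L_n$ of class $C^\ell$. It has *type at most $\mu$* at $p$ if the brackets of length at most $\mu$ of the $L_j,\bar L_j$ span $\mathbb CT_pM$. Put $T'M=\mathcal V^\perp$ and $T^0M=(\mathcal V\oplus\bar{\mathcal V})^\perp$, and denote their ranks by $N$ and $d$.

Let $H:M\to M'$ be a CR map. Choose a local frame $\theta^1,\dots,\theta^{N'}$ of $T'M'$ whose first $d'$ members are real and span $T^0M'$. Involutivity gives $d\theta^a=\sum_b\omega^a_b\wedge\theta^b$. For a row vector $c$ of functions on $M$, set
$$A_j=\big(\omega^a_b(H_*L_j)\big),\qquad \nabla_jc=L_jc+cA_j .$$
This is the natural derivative of sections of $H^*T'M'$ along $\mathcal V$. Let $e_a$ be the standard row vectors.

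**Definition.** The map $H$ is *$(k,\nu)$-nondegenerate* at $p$ if some $N'\times N'$ determinant formed from the rows
$$\nabla_{j_1}\cdots\nabla_{j_i}e_a,\qquad 0\le i\le k,\quad a\le d', \tag{1}$$
has a nonzero $\nu$-jet at $p$. The manifold $M$ is $(k,\nu)$-nondegenerate if its identity map is.

The condition is open in $p$ and independent of the frames. If $M'=\{\rho'=0\}$ is generic in $\mathbb C^{N'}$, one may use the familiar rows $L_{j_1}\cdots L_{j_i}\rho'_{a,Z'}(H,\bar H)$.

The case $\nu=0$ is finite nondegeneracy. A $C^\infty$ generic submanifold is $(k,\nu)$-nondegenerate at $p$ for some $k,\nu$ exactly when it is *formally holomorphically nondegenerate*, meaning that no nonzero formal holomorphic vector field is tangent to it at $p$. Indeed, write $M$ formally as $\bar w=\sum q_\alpha(z,w)\bar z^\alpha$. Both conditions then say that the $dq_\alpha$ have generic rank $N$ (Stanton's criterion; see [BER, Ch. 11] and [BMR]). For abstract $M$ we take this as the definition. A hypersurface of finite D'Angelo type is of finite type and essentially finite, hence formally holomorphically nondegenerate [BER].

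### New results

**Theorem A.** *For all integers $m,\mu,k,\nu$ there is an integer $\ell=\ell(m,\mu,k,\nu)$ with the following property. Let $M$ be a connected CR manifold of dimension $m$, let $M'$ be any CR manifold, and let $H,\tilde H:M\to M'$ be CR maps, all of class $C^\ell$. Suppose that at every point $M$ has type at most $\mu$ and $H$ is $(k,\nu)$-nondegenerate. If $j_p^\ell H=j_p^\ell\tilde H$ at one point $p$, then $H=\tilde H$.*

The hypotheses are open, so for germs they are needed only at $p$. Call $H$ *CR transversal* at $p$ if $H^*T^0_{H(p)}M'=T^0_pM$. CR diffeomorphisms are CR transversal.

**Corollary 1.** *Let $M$ have type at most $\mu$ and be $(k,\nu)$-nondegenerate at $p$. Let $M'$ have the same dimension and CR dimension, and let both be of class $C^\ell$, with $\ell$ as in Theorem A. Then germs at $p$ of CR transversal CR maps $M\to M'$ of class $C^\ell$ are determined by their $\ell$-jets.*

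*In particular, finite jet determination holds for CR diffeomorphisms wherever a $C^\infty$ CR manifold is of finite type and formally holomorphically nondegenerate, and the jet order is locally bounded.*

The hypersurfaces of [BD, BDL] fall under the case $k=1$. Our $\ell$ is much larger than theirs. For $C^\infty$ maps this costs nothing: by Corollary 1, any jet that determines the Taylor series determines the map. For example, we obtain the sharp order in $\mathbb C^2$.

**Corollary 2.** *Germs of $C^\infty$ CR diffeomorphisms between $C^\infty$ hypersurfaces of finite type in $\mathbb C^2$ are determined by their $2$-jets.*

We also obtain a boundary version of H. Cartan's uniqueness theorem. For real-analytic boundaries see [LM1].

**Corollary 3.** *Let $\Omega\subset\mathbb C^N$, $N\ge2$, be a bounded pseudoconvex domain with $C^\infty$ boundary of finite D'Angelo type. There is $\ell=\ell(\Omega)$ with the following property. Let $\Omega'\subset\mathbb C^N$ be a bounded pseudoconvex domain with $C^\infty$ boundary, and let $H,\tilde H:\Omega\to\Omega'$ be proper holomorphic maps. If $H(z)-\tilde H(z)=o(|z-p|^\ell)$ at some $p\in\partial\Omega$, then $H=\tilde H$.*

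The second theorem proves the Baouendi–Ebenfelt–Rothschild conjecture in every codimension, with a locally uniform order.

**Theorem B.** *Let $M\subset\mathbb C^N$ be a connected real-analytic generic submanifold that is holomorphically nondegenerate and of finite type at some point. For every compact $\Sigma\subset M$ there is $\ell$ such that, for all $p\in\Sigma$, local or formal biholomorphisms of $(\mathbb C^N,p)$ preserving $M$ are determined by their $\ell$-jets at $p$.*

Section 6 shows that, for smooth maps, neither finite type nor nondegeneracy can be assumed merely on a dense open set.

### Method

Section 2 adapts known tools: reflection identities, their iteration along Segre chains [BER, BMR], and commutators of flows as in Chow's theorem. Singular differential equations were used for jet determination in [ELZ]. Such equations can have flat solutions, and this is the difficulty in the smooth case.

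The new step is Section 3. We measure the jet of $\tilde H-H$ at $x$ along formal chains whose length is a small power of $|x|$. In this norm the jet satisfies a differential inequality with only a *simple* pole, which excludes solutions vanishing to high order.

## 2. Two identities for the linearized equations

Assume the hypotheses of Theorem A. We work near a point $0$ in coordinates $x\in\mathbb R^m$, and use coordinates in $\mathbb R^{m'}$ on $M'$.

A number is *controlled* if it is bounded in terms of $m,\mu,k,\nu$. The integer $\ell$ will be required to exceed finitely many controlled numbers. Constants $C$ need not be controlled. We write $|j^iu|=\sum_{|\beta|\le i}|\partial^\beta u|$.

### 2.1. Linearization

Regard $\theta$ as an $N'\times m'$ matrix. For a function $u$ with values in $\mathbb C^{m'}$, put
$$f=\theta(H)u,\qquad g=\overline{\theta(H)}\,u,\qquad Pu=\big(L_jf-A_jf,\ \bar L_jg-\bar A_jg\big)_{j\le n}.$$
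The forms $\theta^a,\bar\theta^a$ span $\mathbb CT^*M'$. Hence the components of $u$ are linear combinations of those of $f$ and $g$. Also $f_a=g_a$ for $a\le d'$.

**Lemma 1.** *If $\tilde H(0)=H(0)$ and $u=\tilde H-H$, then $|j^iPu|\le C|j^{i+1}u|^2$ near $0$ for $i\le\ell-2$.*

*Proof.* Subtract $\theta(H)L_jH=0$ from $\theta(H+u)L_j(H+u)=0$. Taylor's formula gives
$$\theta(H)L_ju+(\partial_u\theta)(H)L_jH=Q_j .$$
Here $\partial_u$ is the derivative in the direction $u$, and $Q_j$ is a sum of terms $c\,u_au_b$ and $c\,u_a\partial_iu_b$ with $c\in C^{\ell-2}$. Therefore
$$L_jf=Q_j+(\partial_{L_jH}\theta)(H)u-(\partial_u\theta)(H)L_jH=Q_j+d\theta(L_jH,u)=Q_j+A_jf .$$
Since $u$ is real, the remaining components of $Pu$ are the $\bar Q_j$. Now differentiate. ∎

### 2.2. Reflection

Until §2.4, assume that the data are $C^\infty$. Let $\mathcal R$ be the ring of germs of smooth complex functions at $0$. Treat $u$ as an indeterminate function, and let $\mathcal E$ be the $\mathcal R$-module of finite sums $\sum c_{a\beta}\partial^\beta u_a$. Vector fields act on $\mathcal E$. Let $\mathcal I\subset\mathcal E$ be spanned by all derivatives of the components of $Pu$.

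Let $\mathcal F_i$, $\mathcal F_i^+$ and $\mathcal F_i^-$ be spanned by $\mathcal I$ together with the derivatives of order at most $i$ of the components of $u$, $f$ and $g$ respectively. Then $\mathcal F_i=\mathcal F_i^++\mathcal F_i^-$. Statements about vectors are meant componentwise.

Fix a determinant of rows (1) with nonzero $\nu$-jet at $0$, and let $D$ be its squared modulus.

**Lemma 2.** *We have $L_j\mathcal F_i^+\subset\mathcal F_i^+$, $\bar L_j\mathcal F_i^-\subset\mathcal F_i^-$, and*
$$D^{i+1}\mathcal F_i\subset\mathcal F^+_{i+k}\cap\mathcal F^-_{i+k}.$$

*Proof.* Modulo $\mathcal I$ we have $L_j\partial^\beta f\equiv[L_j,\partial^\beta]f+\partial^\beta(A_jf)$, and the commutator has order at most $|\beta|$. This gives the first inclusion. The second is symmetric.

Next, $L_j(cf)\equiv(\nabla_jc)f$ for every row $c$. So for $a\le d'$ and $i\le k$,
$$(\nabla_{j_1}\cdots\nabla_{j_i}e_a)f\equiv L_{j_1}\cdots L_{j_i}g_a\in\mathcal F_k^- .$$
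Cramer's rule gives $Df\in\mathcal F_k^-$. The identity
$$D^{i+1}\partial_j\xi=D\,\partial_j(D^i\xi)-i(\partial_jD)D^i\xi$$
then gives $D^{i+1}\mathcal F_i^+\subset\mathcal F^-_{i+k}$ by induction on $i$. Symmetrically, $D^{i+1}\mathcal F_i^-\subset\mathcal F^+_{i+k}$. ∎

### 2.3. Formal chains of flows

For $X$ among the $L_j,\bar L_j$, let $C_X(\tau)=e^{\tau X}$, a formal power series of operators. For iterated brackets define $C_{[X,Y]}=C_XC_YC_X^{-1}C_Y^{-1}$. If $Y$ has length $l$, then by induction $C_Y$ is a product of at most $4^l$ exponentials, and
$$C_Y(\tau)=I+\tau^lY+O(\tau^{l+1}). \tag{2}$$

Choose brackets $Y_1,\dots,Y_m$, of lengths $l_j\le\mu$, that are independent at $0$. With indeterminates $\sigma=(\sigma_1,\dots,\sigma_m)$, put
$$T=C_{Y_1}(\sigma_1)\cdots C_{Y_m}(\sigma_m),\qquad G=Tu=\sum_\alpha G_\alpha\sigma^\alpha .$$
The operator $T$ is a product of $s\le m4^\mu$ factors $S=e^{\pm\sigma_iX}$, with $X$ among the $L_j,\bar L_j$. Each factor acts on $\mathcal R[[\sigma]]$ and on $\mathcal E[[\sigma]]$, and satisfies $S(c\xi)=S(c)S(\xi)$. We have $G_0=u$, and $G_\alpha$ has order at most $|\alpha|$ in $u$.

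**Lemma 3 (a common denominator).** *Let $h=sk$. There is $\Delta=\sum\Delta_\alpha\sigma^\alpha\in\mathcal R[[\sigma]]$, with $\Delta_0=D^{n_0}$ and $n_0\le s(h+1)$, such that every coefficient of*
$$F=\Delta G=\sum_\alpha F_\alpha\sigma^\alpha$$
*lies in $\mathcal F_h$.*

*Proof.* Apply the factors of $T$ one at a time, starting from $u\in\mathcal F_0$. Suppose that $\Delta'\cdot T'u\in\mathcal F_i[[\sigma]]$, where $T'$ is the product of the factors applied so far. By Lemma 2, $D^{i+1}\Delta'\cdot T'u$ lies in both $\mathcal F^+_{i+k}[[\sigma]]$ and $\mathcal F^-_{i+k}[[\sigma]]$. The next factor $S$ preserves one of these two modules. Hence
$$S(D^{i+1}\Delta')\cdot ST'u\in\mathcal F_{i+k}[[\sigma]].$$
The new multiplier has constant term $D^{i+1}\Delta'_0$. After $s$ steps we obtain the lemma. ∎

It is essential that $h$ does not depend on $\alpha$.

Put $\pi=\prod_j\sigma_j^{l_j-1}$ and $\lambda=1+\deg\pi\le m\mu$.

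**Lemma 4 (transport).** *There are operators $W_j=\sum_ic_{ij}\partial_{\sigma_i}$, with $c_{ij}\in\mathcal R[[\sigma]]$, such that*
$$\pi\,\partial_{x_j}G=W_jG. \tag{3}$$
*Moreover, each $\partial^\beta u$ is an $\mathcal R$-linear combination of the $G_\alpha$ with $|\alpha|\le\lambda|\beta|$.*

*Proof.* Let $v_i=Tx_i$. If $u$ is a polynomial, then $Tu=u(v)$ by multiplicativity. The chain rule gives
$$\partial_{x_j}G=\sum_i(\partial_{x_j}v_i)\,T(\partial_iu),\qquad \partial_{\sigma_j}G=\sum_i(\partial_{\sigma_j}v_i)\,T(\partial_iu).$$
Each coefficient in these identities is a differential operator in $u$. So the identities hold for all $u$.

By (2), $\partial_{\sigma_j}v=l_j\sigma_j^{l_j-1}\big(Y_jx+O(\sigma)\big)$. The matrix with columns $Y_jx+O(\sigma)$ is invertible over $\mathcal R[[\sigma]]$. The second identity therefore expresses each $\pi T(\partial_iu)$ through the $\partial_{\sigma_j}G$. Substitution in the first gives (3).

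Comparing coefficients in (3) shows that $\partial_{x_j}G_\alpha$ is a combination of the $G_{\alpha'}$ with $|\alpha'|\le|\alpha|+\lambda$. The last assertion follows by induction from $G_0=u$. ∎

### 2.4. Constants and finite smoothness

Define the controlled integers
$$\nu_1=2\nu n_0,\qquad q=\lambda(h+1),\qquad \nu_2=\nu_1(q+1)+q,\qquad K=2\lambda(\nu_1+\nu_2+1).$$
The function $\Delta_0$ vanishes to order at most $\nu_1$ at $0$.

For Theorem A we use Lemmas 3 and 4 only in degrees at most $K$ in $\sigma$. The constructions above may thus be carried out modulo terms of degree greater than $K+\mu$. They then involve a controlled number of differentiations of $L_j$, $A_j$, $\theta(H)$, $u$ and $Pu$. All other operations are algebraic, or inversions of invertible matrices.

Hence the constructions remain valid for data of class $C^\ell$, and the coefficient functions lose only a controlled number of derivatives. In particular, Lemma 3 gives a controlled $J$ such that, near $0$,
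$$|j^1F_\alpha|\le C\big(|j^{h+1}u|+|j^JPu|\big)\qquad(|\alpha|\le K). \tag{4}$$

## 3. An inequality with a simple pole

For a cone $\Gamma$ with vertex $0$, write $\Gamma_t=\{x\in\Gamma:0<|x|\le t\}$.

**Proposition 5.** *There is a controlled integer $B$ such that the following holds once $\ell$ exceeds a controlled bound. Every open half-space with $0$ on its boundary contains $\Gamma\setminus\{0\}$ for some closed convex cone $\Gamma$ with nonempty interior such that*
$$\sup_{\Gamma_t}|x|^{-B}|u|\le C\sup_{\Gamma_t}|x|^{-B}|j^JPu| \tag{5}$$
*for all small $t$ and all $u\in C^\ell$ with $j_0^\ell u=0$. The constant $C$ is independent of $t$ and $u$.*

*Proof.* Let $E=\sum x_j\partial_{x_j}$. At a point $x$ with $0<|x|<1$, put
$$t=|x|,\qquad r=t^{1/(2\lambda)},\qquad \Big\|\sum a_\alpha\sigma^\alpha\Big\|^2=\sum|a_\alpha|^2r^{2|\alpha|}.$$
There is $\gamma=\gamma(m,K)$ such that
$$\gamma^{-1}\|a\|\,\|b\|\le\|ab\|\le\gamma\|a\|\,\|b\| \tag{6}$$
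for all polynomials $a,b$ in $\sigma$ of degree at most $K$. For $r=1$ this follows from compactness of the unit sphere, since a product of nonzero polynomials is nonzero. The substitution $\sigma\mapsto r\sigma$ gives the general case. Summing squares shows that $b$ may be vector-valued. We also have
$$\|\partial_{\sigma_i}a\|\le Kr^{-1}\|a\|,\qquad \|\pi a\|=r^{\lambda-1}\|a\|.$$

In the rest of this proof, $\Delta$, $F$ and the $c_{ij}$ denote their truncations to degree at most $K$.

**Step 1: the cone.** Consider those $\Delta_\alpha$, $|\alpha|\le K$, that have a nonzero $\nu_1$-jet at $0$. They include $\Delta_0$. Choose a thin circular cone $\Gamma$ in the given half-space such that their lowest homogeneous Taylor terms have no zeros on $\Gamma\setminus\{0\}$.

As $x\to0$ in $\Gamma$, we have $|\Delta_0|\ge t^{\nu_1}/C$. By Euler's identity, the coefficients just considered satisfy $|E\Delta_\alpha|\le(\nu_1+o(1))|\Delta_\alpha|$. The others satisfy $|E\Delta_\alpha|=O(t^{\nu_1+1})=o(|\Delta_0|)$. Thus, on $\Gamma$ near $0$,
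$$\|\Delta\|\ge t^{\nu_1}/C,\qquad \|E\Delta\|\le(\nu_1+1)\|\Delta\|. \tag{7}$$

**Step 2: $F$ controls the jet of $u$.** Solve $F_\alpha=\sum_{\beta\le\alpha}\Delta_{\alpha-\beta}G_\beta$ recursively for $G_\alpha$. For $|\alpha|\le q$ this gives
$$|G_\alpha|\le Ct^{-\nu_1(q+1)}\max_{|\beta|\le q}|F_\beta|\le Ct^{-\nu_1(q+1)}r^{-q}\|F\|.$$
Since $r\ge t$, Lemma 4 yields
$$|j^{h+1}u|\le Ct^{-\nu_2}\|F\|. \tag{8}$$

**Step 3: the differential inequality.** Put $W=\sum x_jW_j$. Its coefficients are $O(t)$. Define the polynomial $R$ by
$$\pi\Delta\,EF=\pi(E\Delta)F+\Delta\,WF-(W\Delta)F+R. \tag{9}$$
Without truncation, $R$ would equal $\Delta^2(\pi EG-WG)$, which is zero by (3). The discarded terms have degree at least $K+1$, and $W$ lowers degrees by at most one. Hence $R$ has no terms of degree less than $K$.

The coefficients of $R$ are linear combinations, with bounded coefficients, of the $F_\alpha$ and $EF_\alpha$ with $|\alpha|\le K$. So (4) and (8) give
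$$\|R\|\le Cr^K\big(t^{-\nu_2}\|F\|+|j^JPu|\big).$$
We also have
$$\|\Delta\,WF\|+\|(W\Delta)F\|\le Ctr^{-1}\|\Delta\|\,\|F\|.$$
By (6), the left side of (9) has norm at least $\gamma^{-1}r^{\lambda-1}\|\Delta\|\,\|EF\|$. Dividing and using (7), we obtain
$$\|EF\|\le\big(\gamma^2(\nu_1+1)+Ctr^{-\lambda}\big)\|F\|+Cr^{K-\lambda}t^{-\nu_1}\big(t^{-\nu_2}\|F\|+|j^JPu|\big).$$
By our choices, $tr^{-\lambda}=t^{1/2}$ and $r^{K-\lambda}=t^{\nu_1+\nu_2+1/2}$. Therefore, for small $t$,
$$\|EF\|\le\big(\gamma^2(\nu_1+1)+1\big)\|F\|+Ct^{\nu_2}|j^JPu|.$$

Let $U=(r^{|\alpha|}F_\alpha)_{|\alpha|\le K}$, so that $|U|=\|F\|$. Since $Er=r/(2\lambda)$, we have $|EU|\le\|EF\|+K\|F\|$. Put $B=\lceil\gamma^2(\nu_1+1)\rceil+1+K$, which is controlled. Then
$$|EU|\le B|U|+Ct^{\nu_2}|j^JPu|. \tag{10}$$

**Step 4: integration.** Fix a small $t_0$ and let $\Phi=\sup_{\Gamma_{t_0}}|x|^{-B}|j^JPu|$. We may assume that $\Phi$ is finite. For a unit vector $\xi\in\Gamma$, the function $y(t)=t^{-B}|U(t\xi)|$ is locally Lipschitz on $(0,t_0]$. By (10), $y'\le C\Phi t^{\nu_2-1}$ almost everywhere.

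Take $\ell\ge K+B$. Then $|U|\le C|j^Ku|=o(t^B)$, so $y(t)\to0$ as $t\to0$. Since $\nu_2\ge1$, integration gives $y(t)\le C\Phi t^{\nu_2}$. By (8), $t^{-B}|u(t\xi)|\le C\Phi$. This is (5). ∎

## 4. Proofs of Theorem A and its corollaries

**Proof of Theorem A.** The set $Z$ where the $\ell$-jets of $H$ and $\tilde H$ agree is closed and nonempty. Suppose $Z\ne M$. Since $M$ is connected, there is an open coordinate ball disjoint from $Z$ whose boundary contains a point of $Z$. Take that point as the origin.

Put $u=\tilde H-H$. Apply Proposition 5 to the half-space of directions pointing into the ball. For small $t$, the set $\Gamma_t$ lies in the ball.

On the convex body $\overline{\Gamma_1}$ we have the Landau–Kolmogorov interpolation inequality $\|v\|_{C^i}^2\le C\|v\|_{C^0}\|v\|_{C^{2i}}$. Take $\ell\ge2J+3$, and apply the inequality with $i=J+1$ to $v(x)=u(tx)$. Since $j_0^\ell u=0$, we have $\|v\|_{C^{2i}}\le Ct^\ell$. Together with Lemma 1, this gives
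$$\sup_{\Gamma_t}|j^JPu|\le C\sup_{\Gamma_t}|j^{J+1}u|^2\le Ct^{\ell-2J-2}\sup_{\Gamma_t}|u|\le Ct\sup_{\Gamma_t}|u|. \tag{11}$$

Let $S(t)=\sup_{\Gamma_t}|x|^{-B}|u|$, which is finite because $\ell\ge B$. For $x\in\Gamma_t$, inequality (11) at radius $|x|$ gives $|j^JPu(x)|\le C|x|^{B+1}S(t)$. Then (5) gives
$$S(t)\le Ct\,S(t).$$
So $u=0$ on $\Gamma_t$ for small $t$. The interior of $\Gamma_t$ then lies both in $Z$ and in the ball, a contradiction.

All conditions imposed on $\ell$ were controlled lower bounds, so $\ell$ depends only on $m,\mu,k,\nu$. ∎

**Proof of Corollary 1.** It suffices to show that a CR transversal map $H$ is $(k,\nu)$-nondegenerate at $p$. Let $\eta$, $A_j^0$ and $\nabla_j^0$ be the frame, matrices and operators attached to the identity of $M$. Write $H^*\theta=\Theta\eta$, where $\Theta$ is a square matrix.

Taking the exterior derivative and contracting with $L_j$ gives $A_j\Theta=L_j\Theta+\Theta A_j^0$. Hence
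$$\nabla_j^0(c\Theta)=(\nabla_jc)\Theta .$$
By transversality, each $e_a$ with $a\le d$ equals $c_a\Theta$ near $p$, where $c_a$ is a combination of $e_1,\dots,e_d$. So every row (1) for the identity is a combination of rows (1) for $H$, multiplied by $\Theta$.

Every determinant for the identity is therefore a combination of determinants for $H$. One of the latter must have a nonzero $\nu$-jet at $p$. ∎

**Proof of Corollary 2.** It suffices to consider an automorphism $H$ of $(M,0)$ with the $2$-jet of the identity. Its Taylor series is a formal biholomorphism $\hat H=\mathrm{id}+O(3)$. In $\mathbb C^2$, finite type and finite D'Angelo type coincide. So by Corollary 1 we need only show that $\hat H=\mathrm{id}$.

In suitable coordinates, $M$ is given by $\operatorname{Im}w=\Pi(z,\bar z)$ up to terms of higher weight. Here $\Pi\ne0$ is homogeneous of degree $\mu$ without harmonic terms, and $z,w$ have weights $1,\mu$.

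If $\hat H\neq\mathrm{id}$, its logarithm is a nonzero formal holomorphic vector field, vanishing to order at least $3$, whose real part is tangent to $M$. Its component of lowest weight is a polynomial field with the same properties for the model $\operatorname{Im}w=\Pi$. The flow of that field gives nontrivial holomorphic automorphisms of the model with the $2$-jet of the identity. This contradicts the theorem of [ELZ] that $2$-jets determine local biholomorphisms of real-analytic hypersurfaces of finite type in $\mathbb C^2$. ∎

**Proof of Corollary 3.** The domain $\Omega$ satisfies Condition R by [Ca]. Hence $H$ and $\tilde H$ extend smoothly to $\overline\Omega$ by [BC, DF].

The boundary maps are CR transversal by Fornæss's argument [F]. Namely, near $H(p)$ there is a defining function $\rho'$ with $-(-\rho')^{2/3}$ plurisubharmonic in $\Omega'$. Hopf's lemma gives $-\rho'(H(z))\ge c|z-p|^{3/2}$ on the inner normal, so the normal derivative of $\rho'\circ H$ at $p$ is nonzero.

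By compactness, one triple $(\mu,k,\nu)$ works at all points of $\partial\Omega$. Corollary 1 gives $H=\tilde H$ on an open piece of $\partial\Omega$, and hence on $\Omega$. ∎

## 5. Proof of Theorem B

Let $P$ be the operator of §2.1 for the identity map of $M$, written in real-analytic coordinates and frames. Let $\mathfrak g_p$ be the space of formal solutions of $Pu=0$ at $p$.

**Step 1: reduction to $\mathfrak g_p$.** Let $H$ be a formal automorphism of $(M,p)$ with the $\ell$-jet of the identity, where $\ell\ge1$. It induces an automorphism $H^*$ of the ring of formal functions on $M$ at $p$. The operator $H^*-I$ raises orders by at least $\ell$. So $X=\log H^*$ is a real formal vector field $\sum u_a\partial_a$ with $j_p^\ell u=0$.

The operator $H^*$ preserves formal CR functions, and hence so does $X$. Thus $[L_j,X]$ annihilates the holomorphic coordinates, whose differentials span $T'M$. The formula for $d\theta(L_j,X)$ now gives
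$$L_jf-A_jf=\theta([L_j,X])=0.$$
Since $u$ is real, $u\in\mathfrak g_p$. If $u=0$, then $H=\mathrm{id}$. It therefore suffices to prove that $j_p^\ell$ is injective on $\mathfrak g_p$ for some $\ell$ that is locally bounded in $p$.

**Step 2: a fixed point.** Take any point of $M$ as the origin, and let $\mathcal R=\mathbb C\{x\}$. The points of finite type and the finitely nondegenerate points are both dense in $M$ [BER]. So we can choose $D$ and the brackets $Y_j$ such that the germs $D$ and $\delta=\det(Y_1,\dots,Y_m)$ are nonzero.

Lemmas 2 and 3 do not use the independence of the $Y_j$, and the proof of Lemma 4 works over $\mathcal R[1/\delta]$. Also, $\Delta$ is invertible over $\mathcal R[1/D]$. Hence some power $\phi$ of $D\delta$ satisfies
$$\phi\,\mathcal F_{h+1}\subset\mathcal F_h. \tag{12}$$

For $u\in\mathfrak g_0$, the vector $v=(\partial^\beta u)_{|\beta|\le h}$ therefore solves a fixed linear system $\partial_jv=B_jv$, $1\le j\le m$, over the fraction field of $\mathbb C[[x]]$. Solutions that are independent over $\mathbb C$ are independent over this field. To see this, differentiate a shortest linear relation in which one coefficient equals $1$.

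So $\mathfrak g_0$ is finite-dimensional, and some $j_0^\ell$ is injective on it. This proves finite jet determination at each point.

**Step 3: local uniformity.** We use two theorems of Kashiwara [K] on analytic $\mathcal D$-modules.

* If a coherent $\mathcal D$-module $\mathcal N$ is holonomic off a hypersurface $\{\phi=0\}$, then $\mathcal N[1/\phi]$ is holonomic.
* The inverse image $\psi^*\mathcal N=\mathcal O\otimes_{\psi^{-1}\mathcal O}\psi^{-1}\mathcal N$ of a holonomic module under a holomorphic map $\psi$ is holonomic.

We also use three standard facts. A holonomic module is $\mathcal O$-coherent on a dense open set. A coherent $\mathcal D$-module has analytic support. Its locally finitely generated $\mathcal O$-submodules are $\mathcal O$-coherent.

Complexify $x$ to a small polydisc $\mathcal X\subset\mathbb C^m$. Let $\mathcal N_0=\mathcal D_{\mathcal X}^m/\mathcal I$ be the module of the system $Pu=0$. By (12), it is finitely generated over $\mathcal O$ off $\{\phi=0\}$, hence holonomic there. Its image $\mathcal N$ in $\mathcal N_0[1/\phi]$ is therefore holonomic. The sections $\partial^\beta u_a$ generate $\mathcal N$ over $\mathcal O$. Write $\mathcal N(p)=\mathcal N_p/\mathfrak m_p\mathcal N_p$, where $\mathfrak m_p$ is the maximal ideal of $\mathcal O_p$.

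*Claim.* For every closed analytic set $S\subset\mathcal X$ and every compact $\Sigma\subset\mathcal X$, there is $\ell$ such that the sections $\partial^\beta u_a$ with $|\beta|\le\ell$ span $\mathcal N(p)$ for all $p\in S\cap\Sigma$.

We argue by induction on $\dim S$, starting from the empty set. Only finitely many components of $S$ meet $\Sigma$, so we may assume that $S$ is irreducible. Take a proper resolution of singularities $\psi:\mathcal Y\to S\subset\mathcal X$, with $\mathcal Y$ connected.

The module $\psi^*\mathcal N$ is holonomic. So at some point $y_0$ its stalk is generated over $\mathcal O$ by the pullbacks of the $\partial^\beta u_a$ with $|\beta|\le\ell$, for some $\ell$. Let $\mathcal G$ be the $\mathcal O_{\mathcal Y}$-submodule generated by these pullbacks. Let $\mathcal G'$ be generated by $\mathcal G$ and its first derivatives. The set
$$\mathcal Y'=\operatorname{supp}(\mathcal G'/\mathcal G)\ \cup\ \operatorname{supp}\big(\psi^*\mathcal N/\mathcal D_{\mathcal Y}\mathcal G\big)$$
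is analytic and does not contain $y_0$. Off $\mathcal Y'$ we have $\mathcal G=\mathcal D_{\mathcal Y}\mathcal G=\psi^*\mathcal N$.

The fibre of $\psi^*\mathcal N$ at $y$ is $\mathcal N(\psi(y))$. Hence this $\ell$ works on $S\setminus\psi(\mathcal Y')$. By Remmert's theorem, $\psi(\mathcal Y')$ is analytic, and its dimension is less than $\dim S$. The induction hypothesis proves the claim.

Apply the claim with $S=\mathcal X$ and with $\Sigma$ a compact neighbourhood of $0$. A formal solution $u$ at $p\in\Sigma$ defines a $\mathcal D$-linear map $\mathcal N_{0,p}\to\mathbb C[[x-p]]$. This map kills $\phi$-torsion, so it factors through $\mathcal N_p$. Evaluation at $p$ gives a linear form on $\mathcal N(p)$ that sends the section $\partial^\beta u_a$ to the number $\partial^\beta u_a(p)$.

If $j_p^\ell u=0$, this form vanishes on a spanning set. Then all derivatives of $u$ vanish at $p$, so $u=0$. With Step 1 and a finite cover of the given compact set, this proves Theorem B. ∎

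## 6. Sharpness of the hypotheses

In both examples $M$ is Levi-nondegenerate on a dense open set. Yet it has a nontrivial $C^\infty$ CR automorphism that agrees with the identity to infinite order at $0$.

**Example 1: finite type fails at $0$.** This example is in the spirit of Kossovskiy and Lamel [KL]. Let $M\subset\mathbb C^2$ be given near $0$ by
$$\operatorname{Im}w=|w|^2\arcsin|z|^2 .$$
For $w\ne0$, the local biholomorphism $(Z,W)=(ze^{-1/(2w)},e^{-1/w})$ sends $M$ into the quadric $\operatorname{Im}W=|Z|^2$. The automorphism $(Z,W)/(1-W)$ of the quadric lifts, where $\operatorname{Re}w>0$, to
$$(z,w)\mapsto\Big(z(1-W)^{-1/2},\ \frac{w}{1+w\log(1-W)}\Big).$$
On $M$ we have $\operatorname{Im}w=O((\operatorname{Re}w)^2)$. So $W$, extended by zero to $\operatorname{Re}w\le0$, is a smooth CR function that is flat at $0$. The displayed formula then defines the required automorphism.

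This $M$ is real-analytic and holomorphically nondegenerate. Thus Theorem B does not extend to smooth maps.

**Example 2: formal nondegeneracy fails at $0$.** Let $\chi$ be a smooth function on $\mathbb C$, flat at $0$, that equals $\exp(-(-iw)^{-1/2})$ for $|\arg(-iw)|\le3\pi/4$. Let $M\subset\mathbb C^4$ be given by
$$\operatorname{Im}w=|z_1|^2+\operatorname{Re}\big(\chi(w)z_2\,\overline{\chi(w)^2z_3}\big).$$
Near $0$ on $M$ we have $\operatorname{Im}w\ge-|w|/2$, so $\chi(w)$ is a CR function. The hypersurface has type $2$. It is Levi-nondegenerate where $w\ne0$, as the coordinates $(z_1,\chi z_2,\chi^2z_3,w)$ show. The map $z_2\mapsto z_2+i\chi(w)z_3$, with the other coordinates fixed, is the required automorphism.
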